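\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}
\renewcommand{\rho}{\varrho}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MM}{\mathbb M}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\title[Common values of $\phi(n)$ and $\sigma(m)$]{An asymptotic formula for the number of common values of $\phi(n)$ and $\sigma(m)$}
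\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V_\phi=V_\phi(x)$ and $V_\sigma=V_\sigma(x)$ count the values up to $x$ of Euler's function and of the sum-of-divisors function, and let $V_{\phi,\sigma}(x)$ count their common values. Ford and Pollack showed that $V_{\phi,\sigma}(x)/V_\phi(x)\le(\log\log x)^{-1/2+o(1)}$, and asked how fast this ratio really decays. We prove, unconditionally, that as $x\to\infty$,
\[
V_{\phi,\sigma}(x)\sim 2C\,\frac{\log\log\log x}{\log\log x}\Big(V_\phi\log\frac{V_\phi+V_\sigma}{V_\phi}+V_\sigma\log\frac{V_\phi+V_\sigma}{V_\sigma}\Big),
\]
where $C=0.8178\ldots$ is the constant of Maier and Pomerance.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of results}
For $f\in\{\phi,\sigma\}$, let $V_f(x)$ be the number of values of $f$ in $[1,x]$, and let $V_{\phi,\sigma}(x)$ be the number of integers in $[1,x]$ that are values of both functions. Following work of Pillai, Erd\H{o}s, Hall, Pomerance and Maier (see \cite{MP}), Ford \cite[Theorems 1 and 14]{ford} found the order of $V_f(x)$. Put $a_n=(n+1)\log(n+1)-n\log n-1$, let $\rho=0.5425\ldots$ be the root of $\sum_{n\ge1}a_n\rho^n=1$, and let $C=1/(2|\log\rho|)$. Then, with $\log_k$ the $k$-fold iterated logarithm and $D=2.1769\ldots$,
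\begin{equation}\label{eq:ford}
\begin{gathered}
V_f(x)\asymp\frac{x}{\log x}Y(\log_2x),\\
Y(t):=\exp\big(C(\log t-\log_2t)^2+D\log t-(D+\tfrac12-2C)\log_2t\big).
\end{gathered}
\end{equation}
A recent preprint \cite{OAV} refines this to an asymptotic formula when $f=\phi$.

Erd\H{o}s \cite{erdos} asked whether $V_{\phi,\sigma}(x)\to\infty$. Ford, Luca and Pomerance \cite{FLP} showed that it does, and Garaev \cite{Ga} strengthened their bound to $V_{\phi,\sigma}(x)\ge\exp((\log_2x)^A)$ for each $A$ and all large $x$. Ford and Pollack \cite{FP1} deduced $V_{\phi,\sigma}(x)=x/(\log x)^{1+o(1)}$ from a uniform prime $k$-tuples conjecture. In \cite{FP2} they proved the following upper bound, which is the best we have found in the literature.

\begin{thmA}
As $x\to\infty$, we have $V_{\phi,\sigma}(x)\le(V_\phi(x)+V_\sigma(x))/(\log_2x)^{1/2+o(1)}$.
\end{thmA}

They also raised the problem of finding the rate at which $V_{\phi,\sigma}(x)/V_\phi(x)$ tends to zero. We solve it with an asymptotic formula, assuming no unproved hypothesis. For $\alpha,\alpha'>0$, put
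\[
\mathcal H(\alpha,\alpha'):=\alpha\log\frac{\alpha+\alpha'}{\alpha}+\alpha'\log\frac{\alpha+\alpha'}{\alpha'}=\int_0^\infty(1-e^{-\alpha s})(1-e^{-\alpha's})\frac{ds}{s^2}.
\]

\begin{thm}\label{thm:main}
As $x\to\infty$,
\[
V_{\phi,\sigma}(x)\sim2C\,\frac{\log_3x}{\log_2x}\,\mathcal H\big(V_\phi(x),V_\sigma(x)\big).
\]
In particular, $V_{\phi,\sigma}(x)/V_\phi(x)\asymp\log_3x/\log_2x$.
\end{thm}

The proof gives no rate of convergence, and it does not decide whether $V_\phi(x)/V_\sigma(x)$ has a limit.

\subsection{Sketch}
Put $N=\log_2x$. A typical $f$-value up to $x$ is $v=f(p_0)f(p_1)d$, where $\log_2p_1\approx\rho N$ and $d$ is an $f$-value with $\log_2d\approx\rho^2N$. In \S\ref{sec:sets} we select the relevant $d$ and show that their reciprocal sum $S_f$ is about $a_1(L/N)V_f(x)(\log x)/x$, where $L\sim2C\log N$. This rests on the fundamental simplex of \cite{ford}. As in \cite{OAV}, we treat most prime factors of a preimage as continuous variables and keep a bounded tail exactly.

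Next we fix $v$ and ask how many such representations it has. The numbers of $\phi$- and $\sigma$-representations turn out to behave as independent Poisson variables, with means about $S_\phi AB/\log x$ and $S_\sigma AB/\log x$. Here $A$ depends on the small prime factors of $v$ and has mean $1$, while $B$ depends on the large ones and exceeds $s$ with probability about $1/(a_1s)$. Crucially, $A$ and $B$ are the same for the two functions (\S\ref{sec:model}). Integrating over $B$ gives $x\mathcal H(S_\phi,S_\sigma)/(a_1\log x)$ common values, as claimed (\S\ref{sec:count}). Moments of a representation count were used in a similar spirit in \cite{FLP2}.

The Poisson law requires the prime $k$-tuples conjecture on average over coefficients of size $x^{o(1)}$. We obtain this from a trilinear estimate, Theorem \ref{thm:T}, proved by the determinant method of \cite{OAPD}. That method grew out of \cite{HR} and has been developed in \cite{LWW,Li,Hu}. We take from \cite{OAPD} the passage to a determinant equation, the lift to lattice vectors carrying lists of primes, the Diophantine restriction, and the averaging over frames. Our application needs an arbitrary coefficient depending jointly on two variables, which the estimate in \cite{OAPD} does not allow. To obtain it we take one prime much larger than those in the lists and use matrix concentration inequalities. No result from these preprints is assumed.

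\subsection*{Notation}
The letters $p$ and $\ell$ denote primes. We write $f(p)=p-\ve$, so that $\ve=1$ for $\phi$ and $\ve=-1$ for $\sigma$. The largest prime factor of $n$ is $P^+(n)$, and $n$ is \emph{$y$-rough} if it has no prime factor $\le y$. We put $\Gamma_y=\prod_{\ell\le y}(1-1/\ell)^{-1}$, and $\nu_y$ is $\Gamma_y$ times the indicator function of the $y$-rough numbers. The \emph{scale} of $p$ is $\max(0,\log_2p)$, and $X_t=\exp(e^t)$. The numbers of prime factors of $n$ of scale at most $u$, with and without multiplicity, are $\Omega(n;u)$ and $\omega(n;u)$. The \emph{mass} $S(\mathcal A)$ of a set of integers is its reciprocal sum. The letter $\eta$ denotes a small positive constant, not always the same. Distances between probability laws are in total variation. Throughout,
\[
N=\log_2x,\qquad L=\lfloor2C(\log N-\log_2N)\rfloor,\qquad Y_1=Y(N),\qquad Y_2=Y_1L/N.
\]

\section{Preliminaries}

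\subsection{Anatomical tools}
We use without comment the fundamental lemma of the sieve, the Bombieri--Vinogradov theorem, and the usual bounds for smooth numbers and for divisor sums in progressions; see \cite{IK}. We also use the upper bound sieve. In particular, $k$ linear forms with discriminant $E\ne0$ are simultaneously prime for $\ll_kX(\log_2(|E|+10))^k/(\log X)^k$ arguments up to $X$.

A prime $p$ is \emph{$S$-normal} if $f(p)$ has at most $2\log_2S$ prime factors up to $S$ and, whenever $S\le U<T\le f(p)$, the number in $(U,T]$ is within $\sqrt{\log_2S\log_2T}$ of $\log_2T-\log_2U$. Prime factors are counted with multiplicity.

\begin{lem}[{\cite[Lemma 2.6 and \S8]{ford}}]\label{lem:normal}
There are $\ll X(\log_2X)^5(\log X)^{-1}(\log S)^{-1/6}$ primes up to $X$ that are not $S$-normal.
\end{lem}

\begin{lem}\label{lem:max}
Let $t_1'\ge\dots\ge t_k'\ge0$. An integer $v$ has at most $\prod_{i=1}^k(1+1/i)^{\Omega(v;t_i')}$ factorizations $n_0\cdots n_k$ with $P^+(n_i)\le X_{t_i'}$ for all $i\ge1$. If $t_0\ge t_1\ge\cdots$ is a sequence that is eventually zero, and $m(u)=\sum_{j\ge0}\min(u,t_j)$, then
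\[
\sum_{i\ge1}\big(m(t_i')\log(1+1/i)-t_i'\big)\le\sum_{i\ge1}a_it_i,
\]
with equality when $t_i'=t_i$ for all $i\ge1$.
\end{lem}

\begin{proof}
A prime whose scale is at most $t_i'$ for exactly $j$ values of $i$ can be placed in $j+1$ ways. This gives the first claim. Since $i\log(1+1/i)<1<(i+1)\log(1+1/i)$, the $i$th summand is largest at $t_i'=t_i$. The coefficient of $t_j$ in the resulting sum is $(j+1)\log(1+1/j)-1+\log j=a_j$.
\end{proof}

\subsection{Structural tools}
List the prime factors of $n$ with multiplicity as $p_0\ge p_1\ge\cdots$. Let $t_j$ be the scale of $p_j$, with $t_j=0$ once the list has ended. Define $g_0=1$ and $g_j=\sum_{i=1}^ja_ig_{j-i}$. By \cite[Lemmas 3.4 and 3.7, Corollary 3.5]{ford},
\begin{equation}\label{eq:g}
g_j=\lambda\rho^{-j}+O(1),\qquad Lg_L\asymp N,\qquad Y_1\asymp\frac{N^L}{L!\,g_1\cdots g_L},
\end{equation}
for a constant $\lambda>0$.

\begin{lem}[{\cite[Lemma 4.2]{ford}; see also \cite[\S2]{FP2}}]\label{lem:42}
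Let $J\ge2$, $0<\omega<1/10$, and let $t=\log_2X$ be large. The number of $f$-values up to $X$ having a preimage with $\sum_{i=1}^Ja_it_i\ge(1+\omega)t$ is $\ll V_f(X)t^6\exp(-\omega^2t/(600J^3\log J))$.
\end{lem}

Call an $f$-value $v$ \emph{regular} if it exceeds a large constant and each of its preimages satisfies
\begin{equation}\label{eq:reg}
p_0\ne p_1,\qquad t_0\ge\log_2v-1,\qquad\sum_{1\le i\le(\log t_0)^2}a_it_i\le t_0+t_0^{0.9}.
\end{equation}
Since $a_1+a_2>1.29$, the last inequality implies $t_2\le0.8t_0$.

\begin{lem}\label{lem:reg}
There are $\ll X(\log X)^{-1}\exp(-\sqrt{\log_2X})$ irregular $f$-values up to $X$. In particular, the irregular values have finite mass.
\end{lem}

\begin{proof}
Let $v\in(X/2,X]$ and $t=\log_2X$. Every preimage satisfies $X/t\ll n\ll Xt$. Discarding $O(X/\log^2X)$ values, we may assume that every preimage has $\Omega(n)\le10t$ and no repeated prime factor above $X^{1/3}$. Apply Lemma \ref{lem:42} with $J=\lceil(\log t)^2\rceil+1$ and $\omega=t^{-0.1}/2$. Outside its exceptional set $t_2\le0.8t$, so $p_0\ge X^{0.4}$, and \eqref{eq:reg} follows.
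\end{proof}

Call $n$ \emph{slack} if $\Omega(n)\le(\log t_0)^2$, $t_1\le0.9t_0$ and $\sum_{i\ge1}a_it_i\le t_0-t_0^{0.9}$. The next lemma is a form of the sieve argument of Maier and Pomerance \cite{MP}; compare \cite[\S5]{ford}.

\begin{lem}\label{lem:slack}
There is a set of slack integers, called \emph{exceptional}, with the following properties. Two nonexceptional slack integers with the same $f$-value have the same largest prime factor. There are $\ll X(\log X)^{-1}\exp(-(\log_2X)^{0.05})$ exceptional $n$ with $f(n)\le X$, and so $\sum1/f(n)$, taken over all exceptional $n$, converges.
\end{lem}

\begin{proof}
Consider slack $n$ with $X/2<f(n)\le X$, where $X$ is a large power of $2$. Put $t=\log_2X$ and $S=X_{t^{0.1}}$. Then $n=p_0m$ with $m=X^{o(1)}$, and the possible $m$ have $\sum1/f(m)\le\exp(O(\log^3t))$. Declare $n$ exceptional if it has a prime factor that is not $S$-normal, or a squarefull divisor exceeding $\exp(t^{0.1})$. By Lemma \ref{lem:normal} there are acceptably few such $n$. The remaining $n$ satisfy
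\begin{equation}\label{eq:anat}
\Omega(f(n);u)\le\sum_j\min(u,t_j)+O(t^{0.56})\qquad(u\ge0).
\end{equation}
We count those for which $f(n)=f(n')$ with $n'$ another remaining integer and $P^+(n')\ne P^+(n)$; these are the other exceptional integers.

Fix the $S$-smooth part of $n$ and the primes above $S$ that divide both $n$ and $n'$. This costs a factor $\exp(O(\log^3t))$. After cancellation,
\[
e\,f(p_0)f(\tilde p_1)\cdots f(\tilde p_k)=e'f(q_0)\cdots f(q_{k'}),
\]
where the displayed primes are distinct, $q_0=P^+(n')>q_1>\cdots$, the number $e$ is fixed, and $P^+(ee')\le2S$. Fix the integer parts of all scales, at a similar cost. Order the prime factors of the common value, with multiplicity, and assign each to one factor on each side. Take as variables the largest prime factors of the shifted primes, omitting any that are at most $2S$, and fix the pattern in which they occur.

Sum over these variables by the sieve, starting with the largest. At each stage, the current variable occurs in only one or two of the primality conditions that remain, and if there are two then the forms are distinct. We gain a factor $t^{O(1)}e^{-u}$ for each displayed prime of scale $u>2t^{0.1}$. The largest variable exceeds $X^{1/4t}$, so it supplies a further factor $t^{O(1)}/\log X$.

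Next sum the reciprocals of what is left of the factors on the left-hand side. Each such sum is $O(e^u)$, where $u$ is the scale of the corresponding prime, and this cancels the gain from that side. Finally, count the factorizations on the right by Lemma \ref{lem:max} and \eqref{eq:anat}. Their number, multiplied by the gains from $q_1,\dots,q_{k'}$, is at most $\exp(\sum a_it_i+t^{0.6})$. The gain from $q_0$ is $t^{O(1)}e^{-t}$. As $n$ is slack, the total is $\ll X(\log X)^{-1}\exp(-t^{0.8})$.
\end{proof}

\subsection{Probabilistic tools}
We write $\|\cdot\|$ for the operator norm. By Schur's test, $\|\mathbf A\|^2$ is at most the largest absolute row sum of $\mathbf A$ times the largest absolute column sum.

\begin{lem}\label{lem:matrix}\mbox{}
\begin{enumerate}
\item Let $R_i$ be independent random diagonal $0$--$1$ matrices, supported on fixed disjoint sets of coordinates, and suppose that $R=\sum R_i$ has $\|\E R\|\le\delta$. Let $\mathbf A$ be a fixed matrix with $n$ columns. Then, with probability at least $1-n2^{-u}$,
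\[
\|R\mathbf A\|^2\le6\delta\|\mathbf A\|^2+u\max\|R_i\mathbf A\|^2,
\]
the maximum being over all $i$ and all possible values of $R_i$.
\item Let $\mathbf A$ be a bounded Hermitian matrix function of finitely many independent variables. Let $\mathbf A^{(i)}$ result from resampling the $i$th variable, and let $\mathbf V=\frac12\sum_i\E'(\mathbf A-\mathbf A^{(i)})^2$, where $\E'$ averages over the resampling. Then $\E\operatorname{tr}(\mathbf A-\E\mathbf A)^{2k}\le(4k)^k\,\E\operatorname{tr}\mathbf V^k$ for all integers $k\ge1$.
\end{enumerate}
\end{lem}

Part (i) is the matrix Chernoff bound \cite[Theorem 1.1]{Tr} applied to $\sum\mathbf A^*R_i\mathbf A$; this way of treating random submatrices goes back to \cite{RV}. Part (ii) is \cite[Theorem 4.2]{PMT}.

\begin{lem}\label{lem:mart}
Let $(M_t)$ be a finite nonnegative martingale with mean $m$. Suppose that, given the past, $M_{t+1}\le M_t/2$ with probability at least $1/3$. Then $\E\min(1,\sum_tM_t)^2\ll m$.
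\end{lem}

\begin{proof}
Define the concave function $\Psi$ by $\Psi(0)=0$ and $\Psi'(u)=1/(1+\sqrt u)$. On $[0,u/2]$ it lies below its tangent at $u$ by $\gg\min(u,1)\sqrt u$. Telescoping $\E\Psi(M_t)$ gives $\sum_t\E\min(M_t,1)M_t^{1/2}\ll m$. The same argument for $\sqrt u$ shows that the conditional mean of $M_{t+1}^{1/2}$ is at most $(1-\eta)M_t^{1/2}$. Hence
\[
\E\Big(\sum_t\min(M_t,1)\Big)^2\le2\sum_{t\le t'}\E\min(M_t,1)M_{t'}^{1/2}\ll m.\qedhere
\]
\end{proof}

Let $v$ be a random formal product of primes with independent exponents and $\PP(\ell^j\mid v)=\ell^{-j}$. Put $y=X_{N/3}$ and
\[
B(T',T'')=\Gamma_y\sum_{\substack{r\mid v,\ r\ y\text{-rough}\\T'<\log_2r\le T''}}\frac1{\log r}.
\]

\begin{lem}\label{lem:B}
We have $\PP(B(T',T'')>s)\ll1/s+1/y$ for all $s>0$. If $N/2\le T\le N$, $\log s=a_1(T-N/3)+O(N^{0.9})$, $T'\le T-N^{0.91}$ and $T''\ge T+N^{0.91}$, then $\PP(B(T',T'')>s)\sim1/(a_1s)$.
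\end{lem}

\begin{proof}
Take a Poisson process of rate $1$ on $(0,\infty)$. For a finite nonempty set $\mathcal S$ of its points put $\Sigma_{\mathcal S}=\sum_{\tau\in\mathcal S}e^\tau$, and let $R=\sum_{\mathcal S}1/\Sigma_{\mathcal S}$. This is almost surely finite, since $2<e$. Assign to the primes $\ell>y$ consecutive intervals of lengths $-\log(1-1/\ell)$. Outside an event of probability $O(1/y)$, this matches the prime factors $\ell>y$ of $v$ with points $\tau=\log_2\ell-N/3+o(1)$. As $\Gamma_y\sim e^\gamma\log y$, it suffices to study $e^\gamma R$ and its truncations.

Removing the first point $\tau$ gives
\[
R=MR'+e^{-\tau}\Big(1-\sum_{\mathcal S}\frac1{\Sigma'_{\mathcal S}(1+\Sigma'_{\mathcal S})}\Big),\qquad M=2e^{-\tau},
\]
where the dashes refer to an independent copy of the process. We have $\E M=1$ and $\E M\log M=a_1/2$. The sums $\Sigma_{\mathcal S}$ have as their intensity the Buchstab function $b(u)$. From $(ub(u))'=b(u-1)$ and $b(u)\to e^{-\gamma}$ we find that $\int_1^\infty b(u)\,du/(u^2+u)=1-e^{-\gamma}$. So $R-MR'$ is integrable, with mean $e^{-\gamma}/2$. Goldie's implicit renewal theorem \cite[Theorem 2.3 and Corollary 2.4]{Go} states that under these conditions, and with $\log M$ nonarithmetic,
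\[
s\,\PP(R>s)\to\frac{\E(R-MR')}{\E M\log M}=\frac{e^{-\gamma}}{a_1}.
\]

It remains to justify the truncation. Let $R_n$ be the part of $R$ with $n-1<\log\Sigma_{\mathcal S}\le n$. It is at most $e^{1-n}2^{k}$, where $k$ is the number of points up to $n$. So $\E R_n^{1+\theta}\ll\exp(n(a_1\theta+O(\theta^2)))$. Put $n_0=T-N/3$ and take $\theta=\pm N^{-1/2}$. For $|n-n_0|\ge N^{0.91}/2$ we obtain
\[
\PP\big(R_n>s/(Nn^2)\big)\ll(Nn)^{O(1)}s^{-1}\exp(-\eta|n-n_0|N^{-1/2}).
\]
The sum of these bounds is $o(1/s)$.
\end{proof}

\section{Definition of the sets $\GG_1$ and $\GG_2$}\label{sec:sets}

The sets in this section depend on $f$. When a value is to play the part of $f(p_kp_{k+1}\cdots)$, we number the prime factors of its preimages starting from $k$. Put
\[
s_j=t_j-\sum_{j<i\le L}a_{i-j}t_i,\qquad\Theta_k=\sum_{j=k}^Lg_js_j=\sum_{j=k}^Lt_j\sum_{0\le i<k}g_ia_{j-i}\quad(k\ge1).
\]
Then $t_j=\sum_{i=j}^Lg_{i-j}s_i$, $\Theta_1=t_0-s_0$ and $\Theta_2=\Theta_1-a_1s_1$. For $k\in\{1,2\}$, let $\DD_k$ be the set of $f$-values all of whose preimages $n=p_kp_{k+1}\cdots$ satisfy $\Omega(n)\le10N$ and $\Theta_k\le N+2N^{0.9}$.

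\begin{lem}\label{lem:reduce}
All but $O(V_f(x)/N)$ of the $f$-values $v\le x$ can be written as $v=f(p_0)f(p_1)d$, where
\[
p_0>x^{1/3},\quad N/10\le t_1\le N-4\log N,\quad P^+(d)\le p_1,\quad f(p_1)d\in\DD_1,\quad d\in\DD_2,
\]
and where $s_0,s_1\ge-2N^{0.9}$ for every preimage $p_2p_3\cdots$ of $d$.
\end{lem}

\begin{proof}
Discard $v$ if $v\le x/\log x$, if $v$ is irregular, or if some preimage has $\Omega(n)>10N$. Discard it also if it is divisible by $m$ or by $f(m)$ for a squarefull $m>\log^4x$. This removes $O(x/\log x)$ values. Choose a preimage, and put $v_1=v/f(p_0)$. Since $p_0>x^{1/3}$, each $v_1$ accounts for $O(x/(v_1\log x))$ values $v$. So we may assume that $v_1$ is regular, and write $v_1=f(p_1)d$.

We restrict $t_1$ by an argument from \cite[\S3]{FP2}. Fix $j\ge0$ and $b>0$. By \eqref{eq:ford}, the values $f(n)\le x$ for which $\Omega(n)\le10N$ and $n$ has at most $j$ prime factors of scale above $bN$ have mass at most $Y_1N^{j+1+2C\log b+o(1)}$. Taking $j=0$ and $b=1/10$ disposes of $t_1<N/10$. If $t_1>N-4\log N$, then \eqref{eq:reg} gives $\sum_{j=2}^La_jt_j<0.62N$, whereas $\sum_{j\ge2}a_j\rho^j>0.79$. So $t_j\le0.9\rho^jN$ for some bounded $j\ge2$, and such $d$ have mass $O(Y_1N^{-1.1})$. These $p_1$ have mass $O(\log N)$, so this case is also negligible.

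Now $v_1=x^{o(1)}$, $d\le p_1^{1+o(1)}$ and $P^+(d)\le p_1$. Our conditions on squarefull numbers ensure that no preimage of $v_1$ is divisible by $p_0$, and that no preimage of $d$ is divisible by $p_0$ or $p_1$. So all these preimages extend to preimages of $v$. A preimage of $d$ has at most one prime factor above $p_1$, and its scale is then $t_1+o(1)$, so reordering is harmless. The remaining claims follow from \eqref{eq:reg} for $v$ and $v_1$.
\end{proof}

Fix a large integer $H$ and put $J=L-H$. We write $\delta_H$ for any quantity such that $\limsup_{x\to\infty}|\delta_H|$ tends to $0$ as $H\to\infty$. Put $\theta_j=t_jL/(\rho^jN)$. Call $p_kp_{k+1}\cdots$ \emph{typical} if
\begin{enumerate}
\item[(1)] the list ends by index $L+H$, and $|\theta_j-(L-j)|\le H^{2/3}$ for $J<j\le L$;
\item[(2)] $|\theta_j-(L-j)|\le3(L-j)^{2/3}$ and $s_j\ge t_j^{0.95}$ for $k\le j\le J$;
\item[(3)] $\Theta_k\le N-N^{0.95}$.
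\end{enumerate}
Let $\mathcal T$ be the set of $f$-values $e$ having a preimage $p_{J+1}p_{J+2}\cdots$ that satisfies (1), and choose one such preimage for each $e$. Then $e=O_H(1)$ and $\Theta_{J+1}(e)\ll HN/L$. Let $\Delta_k(e)$ be the simplex of real $(t_k,\dots,t_J)$ for which $s_k,\dots,s_J\ge0$ and $\Theta_k\le N$, the later $t_j$ being taken from the chosen preimage. Using the coordinates $g_js_j$, we see that
\begin{equation}\label{eq:vol}
\operatorname{vol}\Delta_k(e)=\frac{(N-\Theta_{J+1}(e))^{J-k+1}}{(J-k+1)!\,g_k\cdots g_J}.
\end{equation}
Let $\Delta_k$ be the disjoint union of these simplices, with $1/e$ times Lebesgue measure on $\Delta_k(e)$.

Lay intervals of lengths $1/f(p)$ end to end, in increasing order of $p$. By Mertens' theorem we can arrange that the interval of $p$ lies within $O(1/\log p)$ of its scale. A typical tuple $(p_k,\dots,p_J,e)$ then corresponds to a box in $\Delta_k$ of measure $1/d$, where $d=f(p_k)\cdots f(p_J)e$. Call the tuple \emph{good} if, in addition, none of the slack integers $p_jp_{j+1}\cdots$ with $k\le j\le J$ is exceptional. By Lemma \ref{lem:slack}, distinct good tuples give distinct $d$. Let $\GG_k$ be the set of these $d$.

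\begin{prop}\label{prop:sets}
For $k\in\{1,2\}$, we have $S(\DD_k\setminus\GG_k)\le\delta_HY_k$, and the good tuples fill a proportion $1-\delta_H$ of $\Delta_k$. Moreover,
\[
S(\GG_1)=(1+\delta_H)\frac{V_f(x)\log x}x,\qquad S(\GG_2)=(1+\delta_H)\frac{a_1L}NS(\GG_1)\asymp Y_2.
\]
\end{prop}

\begin{proof}
Write $h=L-j$. We start with a remark on the simplex $\{u_j\ge0,\ \sum_{j=k}^iu_j\le N'\}$, where $L-i$ is fixed and $N'=N(1+O(1/L))$. A uniform point of it is $u_j=N'\mathsf e_j/\sum_{l=k-1}^i\mathsf e_l$, with independent standard exponential variables $\mathsf e_l$. By \eqref{eq:g} and the law of the iterated logarithm, with probability at least $1-\delta$,
\begin{equation}\label{eq:lln}
\frac{L}{\rho^jN}\sum_{l=j}^i\frac{g_{l-j}u_l}{g_l}=i-j+O_\delta\big((i-j+1)^{0.6}\big)\qquad(k\le j\le i).
\end{equation}
If $i\ge J$, then with probability $1-O(H^{-1/2})$ we also have $\mathsf e_j\ge h^{-3/2}$ for all $j\le J$. In that case
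\begin{equation}\label{eq:margin}
u_j/g_j\gg\rho^{-h}h^{-3/2}\quad(k\le j\le J),\qquad N'-\textstyle\sum u_j\gg NL^{-5/2}.
\end{equation}

Apply this to $\Delta_k(e)$, with $u_j=g_js_j$. For $j\le J$, the number $\theta_j$ is the left side of \eqref{eq:lln} plus the solution of $\theta_j=\sum_la_l\rho^l\theta_{j+l}$ with the given tail. This solution is an average of the $\theta_{J+l}$ with exponentially decaying weights, so it is within $H^{2/3}+O(1)$ of $H$. Hence typical tuples fill a proportion $1-\delta_H$ of $\Delta_k$.

Now let $d\in\DD_k$, take any preimage, and put $v_j=f(p_jp_{j+1}\cdots)$. Suppose that $v_k,\dots,v_i$ are regular, where $i<L$. Then
\[
\sum_{j<l\le L}a_{l-j}t_l\le(1+h^{-3})t_j+b_j\qquad(k\le j\le i),
\]
where $b_j$ is a suitable constant multiple of $e^{2\sqrt h}$. Indeed, this follows from \eqref{eq:reg} if $(\log t_j)^2\ge h$, and is trivial otherwise. After enlarging the constant, it remains true throughout the box of $(p_k,\dots,p_i)$. Rescale as in \cite[\S3]{ford}, putting
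\[
\tau_j=t_j\prod_{k\le l<j}(1+(L-l)^{-3})^{-1},\qquad u_j=g_j\Big(\tau_j-\sum_{j<l\le i}a_{l-j}\tau_l+b_j\Big).
\]
Then $u_j\ge0$ and $\sum u_j\le N':=N+3N^{0.9}+\sum g_jb_j=N(1+O(1/L))$. The map $\tau\mapsto t$ has bounded Jacobian. Since $jg_j/N\ll\rho^h$, the possible $(p_k,\dots,p_i)$ satisfy
\begin{equation}\label{eq:prefix}
\sum\frac1{f(p_k)\cdots f(p_i)}\ll\frac{N^{i-k+1}}{(i-k+1)!\,g_k\cdots g_i}\ll\rho^{L-i}Y_k.
\end{equation}
The same bound holds for initial segments of typical tuples. So by Lemma \ref{lem:slack}, the typical tuples that are not good have measure $O(\rho^HY_k)$.

Fix $H_0$ and put $i=L-H_0$. By \eqref{eq:prefix} and Lemma \ref{lem:reg}, the $d$ having a preimage with some $v_j$ irregular, $j\le i$, have mass $O(\rho^{H_0}Y_k)$. For the other $d$, suppose that $T<\log_2v_i\le T+1$. Then $t_i\ge T-1$, which reduces the bound for $\sum_{j<i}u_j$ by $g_i(T-1)/3$. The mass of these $d$ is therefore $\ll Y_k\exp(-\eta\rho^{H_0}T+O(\log^2T))$. At a further cost $\rho^{H_0}Y_k$ we may thus assume that $v_i=O_{H_0}(1)$ for every preimage. A subset of the $u$-simplex of relative volume $\delta$ now accounts for mass $O_{H_0}(\delta Y_k)$.

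If \eqref{eq:lln} holds, then undoing the rescaling gives
\[
\theta_j=h+O(1+h^{0.6}),\quad s_j=(1+O(h^{-2}))\frac{u_j}{g_j}+O\Big(\frac{\rho^{-h}}{h^2}\Big),\quad\Theta_k=N-N'+\sum u_j+O\Big(\frac N{L^3}\Big),
\]
where $j\le i$ in the second formula and the constants depend on $H_0$ and $\delta$. Together with \eqref{eq:margin}, these make the preimage typical once $H$ is large. Choose $H_0$, then $\delta$, then $H$. We conclude that, apart from mass $\delta_HY_k$, every preimage of $d\in\DD_k$ is typical. For such $d$ we may replace the tail of one preimage by the chosen preimage of its value. This exhibits $d$ as coming from a typical tuple, and so $S(\DD_k\setminus\GG_k)\le\delta_HY_k$.

Lemma \ref{lem:reduce} and the prime number theorem now give $V_f(x)\le(S(\GG_1)+\delta_HY_1)x/\log x$. Conversely, if $d\in\GG_1$ and $\sqrt x<f(p_0)\le x/d$, then $p_0p_1\cdots$ is slack. So Lemma \ref{lem:slack} gives $V_f(x)\ge(1+o(1))S(\GG_1)x/\log x$. This evaluates $S(\GG_1)$. By \eqref{eq:vol}, the measures of $\Delta_2$ and $\Delta_1$ have ratio $(1+o(1))a_1L/N$. In particular $\Delta_k$ has measure $\gg Y_k$, and the remaining claims follow.
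\end{proof}

\section{The fundamental trilinear estimate}\label{sec:T}

The letters introduced in this section are local to it. Fix $0<\beta\le1/100$ and $\ve=\pm1$. For large $\LL$, put $Z=\exp(\LL^{0.7})$ and $K=\lfloor\log\LL/\sqrt{\log_2\LL}\rfloor$. A \emph{mark} is a product of primes $p\ell_1\cdots\ell_K$ with
\[
\LL^{\beta/10}<\log\ell_1<\dots<\log\ell_K\le\LL^{\beta/5},\qquad\LL^\beta<\log p\le\LL^{2\beta}.
\]
Let $\Lambda'(n)$ be $\log n$ for prime $n$ and $0$ otherwise.

\begin{thm}\label{thm:T}
Let $\LL/4\le\log X\le4\LL$ and $\exp(\LL^{1/10^4})\le y\le Z$. Suppose that $|\gamma(a,c)|\le1$ and that $\gamma(a,c)=0$ unless $a$ is a mark. Then, for every fixed $B$,
\[
\sum_{c\le Z}\sum_{h\ge1}\Big|\sum_{a\le X/ch}\gamma(a,c)\,(\Lambda'-\nu_y)(cah+\ve)\Big|\ll_{\beta,B}X\LL^{-B}.
\]
\end{thm}

\begin{rmks}\mbox{}
\begin{enumerate}
\item By Cauchy--Schwarz and divisor bounds, we may discard any set of terms on which $cah$ takes $O(X\LL^{-B'})$ values, if $B'$ is large enough. In particular we may discard those with $\tau(ch)$ above a large power of $\LL$. So the theorem still holds if each $c$ is repeated $\tau(c)^{O(1)}$ times with different coefficients, and each $h$ is repeated $\tau(h)^{O(1)}$ times.
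\item Suppose that the primes $\ell$ in the two ranges, outside a set of bounded mass, are selected independently with probabilities $\gg1/\ell$. Since $K=o(\log\LL)$, their product is divisible by a mark with probability $1-O(\LL^{-\eta})$.
\end{enumerate}
\end{rmks}

The rest of this section proves the theorem. Put
\[
M=\lfloor\LL^{\beta/2}\rfloor,\qquad E=\exp(\LL^{0.8\beta}),\qquad Q=\exp(\LL^{0.9\beta}),\qquad R=X^{1/100}.
\]
By the Vinogradov--Korobov region and the Landau--Page theorem (see \cite[Ch.~9]{Mo}), the Dirichlet $L$-functions of moduli at most $Q^2$ have no zeros with $\Re s\ge1-2\LL^{-0.7}$ and $|\Im s|\le X^3$, except possibly for those induced by one real primitive character $\chi_1$. By Siegel's theorem its conductor $q_1$ exceeds any fixed power of $\LL$. If there is no $\chi_1$, the terms involving it are to be omitted. The Euler factors at primes up to $Z$ contribute $\LL^{O(1)}$ on the line $\Re s=1-\LL^{-0.7}$. So for the other characters, Perron's formula gives
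\begin{equation}\label{eq:mu}
\sum_{\substack{m\in I\\m\ Z\text{-rough}}}\mu(m)\chi(m)m^{-1-it}\ll\exp(-\LL^{0.29})
\end{equation}
for $|t|\le X^2$ and intervals $I\subset[R,X^2]$. In the same way, and with the same error, the sums of $\mu(m)/m$ and $-\mu(m)(\log m)/m$ over $Z$-rough $m\le R$ are $0$ and $\Gamma_Z$.

\subsection{Initial reductions}
We may take $\gamma$ real. Splitting $a$ into short intervals and using Remark (i), we may assume that $A<a\le2A$ and $P<p\le2P$, and replace the condition $cah\le X$ by $ch\le X/A$. Note that $E=Q^{o(1)}$ and $Q=P^{o(1)}$.

On $Z$-rough numbers above $R$, Vaughan's identity reads
\[
\Lambda=\Lambda^\sharp+\mu_{>R}*(\Lambda_{>R}*1),\qquad\Lambda^\sharp=\mu_{\le R}*\log-\mu_{\le R}*\Lambda_{\le R}*1.
\]
Set all these functions equal to zero off the $Z$-rough numbers. The difference from $\Lambda'$ is negligible by Remark (i).

To treat $\Lambda^\sharp-\nu_y$, apply Cauchy--Schwarz in $c,h$. The diagonal is negligible. For marks $a\ne b$, we must evaluate $\sum_hF_1(cah+\ve)F_2(cbh+\ve)$ with $F_1,F_2\in\{\Lambda^\sharp,\nu_y\}$. Expand $\Lambda^\sharp$ over its divisors, which are $Z$-rough and at most $R^2$, and use the fundamental lemma. The divisor conditions are independent unless the two divisors share a prime above $Z$. The primes in $(y,Z]$ alter the expected density by a factor $1+O(\LL/y)$. By the two sums evaluated after \eqref{eq:mu}, all four correlations agree up to $O(\LL^{-B}X/cA)$ for any $B$. They therefore cancel.

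It remains to treat $F=\alpha*\alpha'$, where $\alpha$ is $\mu$ restricted to the $Z$-rough numbers in $(M_0,2M_0]$, and $\alpha'\ll\LL$ is supported on the $Z$-rough numbers in $(N_0,2N_0]$. Here $M_0,N_0\ge R$ and $X/E\le M_0N_0\le3X$.

Confine each $\ell_i$ to the set $\mathcal P_i$ of primes in a dyadic interval, and put $V=\prod_iS(\mathcal P_i)$. The sum of $V$ over all nondecreasing choices of intervals is $O(\LL)$. Take $B_1$ large in terms of $B$, then $B_2$ large in terms of $B_1$, and let $y_0=\LL^{B_2}$. Write $c=c_0c_1$, with $c_0$ the $y_0$-smooth part. By Rankin's method and Remark (i), we may assume $c_0\le\LL^{\beta K/20}$; here we use that $K\log K/\log\LL\to\infty$. Then
\[
d:=M^KV/c_0\ge\LL^{\beta K/5},
\]
which exceeds any fixed power of $\LL$. We may also assume that $ch$ has at most $\LL^{B_1}$ divisors that are $y_0$-rough and at most $Z$. An asterisk will indicate this condition. We shall prove that for each $c_0$,
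\begin{equation}\label{eq:goal}
\Sigma:=\sideset{}{^*}\sum_{c_1,h}\Big|\sum_a\gamma(a,c)F(cah+\ve)\Big|^2\ll\LL^{O(1)}\frac{XAV^2}{c_0}\Big(\LL^{-B}+\frac{\tau(q_1)(q_1,c_0)}{q_1}\Big),
\end{equation}
where the exponent $O(1)$ is absolute. There are $O(\LL X/Ac_0)$ pairs $(c_1,h)$ with $ch\le X/A$. So the theorem follows from \eqref{eq:goal} by Cauchy--Schwarz, on summing over $c_0$ and the intervals.

\subsection{The lifted matrix}
Expand the square, with marks $a$ and $b$. The terms with $(a,b)>1$ or $(ab,ch)>1$ contribute $O(XA\exp(-\LL^{\beta/11}))$, which is negligible. By averaging over a random set $\mathcal S$ of primes, we may assume that the large prime of $b$ lies in $\mathcal S$ and that of $a$ does not. Write $cah+\ve=mn$ and $cbh+\ve=rs$, where $m$ and $r$ carry the coefficient $\alpha$. For coprime $a$ and $b$, the existence of the common cofactor $ch$ is equivalent to
\[
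b(mn-\ve)=a(rs-\ve).
\]

An \emph{array} is a $K\times M$ array of distinct primes whose $i$th row lies in $\mathcal P_i$. Its product $\Pi$ is at most $E$. A \emph{state} consists of a primitive integer vector, a prime $p\in(P,2P]$ called its \emph{label}, and an array. Take two states, with vectors $\bu,\bv$, labels $p,p'$ and products $\Pi,\Pi'$. They are \emph{linked} if the following conditions hold.
\begin{itemize}
\item We have $p\in\mathcal S$ and $p'\notin\mathcal S$, and the arrays differ in exactly one entry of each row.
\item In both arrays the differing entries increase with the row index. If $D$ is the product of the common entries, then $b=p\Pi/D$ and $a=p'\Pi'/D$ are coprime.
\item The number $T=\big(\det(\bu,\bv)-\ve(p\Pi-p'\Pi')\big)/(Dc_0)$ is an integer with $|T|\le H:=P/Q$.
\end{itemize}
A linked pair has $|\det(\bu,\bv)|\le E^2P$. It is \emph{active} if
\[
p\Pi\mid u_1,\qquad p'\Pi'\mid v_1,\qquad u_1v_2\equiv\ve p\Pi,\quad v_1u_2\equiv\ve p'\Pi'\pmod{c_0}.
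\]
Say that a $y_0$-rough number $c_1\le Z$ \emph{hits} the pair if it is coprime to $u_1v_1$ and divides $u_1v_2-\ve p\Pi$. With $\gamma(a,c)=0$ for $c>Z$, put
\[
w=\sum_{c_1\text{ hits}}\gamma(a,c)\gamma(b,c),\qquad\bar w=\sum_{(c_1,u_1v_1)=1}\frac{\gamma(a,c)\gamma(b,c)}{c_1},
\]
except that $w=0$ if more than $\LL^{B_1}$ numbers hit the pair. Fix a smooth even $\psi\ge0$ supported in $[-1,1]$ with integral $1$. Let $\mathfrak c_q$ be the Ramanujan sum, and put
\[
\kappa(T)=H^{-1}\psi(T/H)\sum_{q\le Q}\mathfrak c_q(T).
\]
Let $\mathbf M$ be the matrix with entry $w\one_{T=0}-\bar w\kappa(T)$ at active pairs, and $0$ elsewhere.

Call a state \emph{actual} if its vector is $(p\Pi m,s)$ with $\alpha_m\alpha'_s\ne0$, and give it the coefficient $\alpha_m\alpha'_s$. For $\bu=(p\Pi m,s)$ and $\bv=(p'\Pi'r,n)$ we have
\[
c_0T=b(mn-\ve)-a(rs-\ve).
\]
When $|T|\le H$, primitivity of these vectors is automatic. Indeed, a common prime factor of the coordinates would exceed $Z$ and divide the determinant, which is nonzero since $b\nmid ars$.

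Each term of $\Sigma$ lifts to $\mathcal N:=M^K\prod|\mathcal P_i|^{M-1}$ choices of arrays. Of these, a proportion $O(\exp(-\LL^{\beta/10}/2))$ have a repeated entry or an entry dividing $ch$. So, up to a negligible error, $\mathcal N\Sigma$ is the bilinear form of $w\one_{T=0}$ in the coefficients of the actual states. We show first that the bilinear form of $\mathbf M$ is small. We estimate that of $\bar w\kappa(T)$ in \S\ref{sec:major}.

Call $\theta\in\mathbb R/\Z$ \emph{Diophantine} if $q\theta$ is at distance more than $P^{-1/2}$ from $\Z$ for $1\le q\le P^{1/10}$. Consider a linear form $\lambda(i,j)=\lambda_0(i+j\theta_0)$, with $P\le\lambda_0\le4EP$ and $\theta_0\in[0,1)$ Diophantine. For primitive $\bx$, choose $\bx'$ with $\det(\bx,\bx')=1$ and put $\theta(\bx)=\lambda(\bx')/\lambda(\bx)\bmod1$. The \emph{chart} of $\lambda$ is the set of states with vector $\bx=(i,j)$ such that
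\[
|j|\le E^5P,\qquad p\Pi<\lambda(\bx)\le2p\Pi,\qquad\theta(\bx)\text{ is Diophantine}.
\]
A chart has $P^{O(1)}$ states. It is determined by the position of $(\lambda_0,\lambda_0\theta_0)$ relative to $P^{O(1)}$ lines, so there are only $P^{O(1)}$ charts. For a chart and a matrix $g\in SL_2(\widehat\Z)$, called a \emph{frame}, let $\mathbf M(g)$ be the matrix on the chart obtained by using the vectors $\bu=g\bx$ in the definitions above. Linking and $T$ do not depend on $g$.

\subsection{A random frame}
\begin{lem}\label{lem:random}
Let $k=\lceil\log^2P\rceil$. For each chart, if $g$ has Haar distribution, then
\[
\E\operatorname{tr}\big(\mathbf M(g)\mathbf M(g)^*\big)^k\le P^{O(1)}(d\LL^{-B})^{2k}.
\]
\end{lem}

\begin{proof}
All the matrices below have dimension and norm at most $P^{O(1)}$, so we may ignore events of probability $O(e^{-\LL/2})$.

\emph{Lattice points.} Let $\theta$ be Diophantine and let $e$ be an integer with $1\le|e|\le E$. Consider the parallelogram $j\in I$, $|i+je\theta-i_0|\le W$, where $|I|\le E^{O(1)}P$ and $1\le W\le E^{O(1)}$. A line with primitive direction $(n,q)$ contains $O(WP^{1/2})$ of its integer points if $|q|\le P^{0.06}$, and $O(1+|I|P^{-0.06})$ otherwise. Both bounds are $O(P^{0.95})$. By Pick's theorem, a coset of a sublattice of index $\iota$ therefore has
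\begin{equation}\label{eq:lattice}
O(W|I|/\iota+P^{0.95})
\end{equation}
points in the parallelogram.

\emph{Degrees.} An \emph{edge} is a linked pair with $T=0$. Fix its first state, with vector $\bx$, and write the second vector as $i\bx+j\bx'$. Then
\[
j=\ve(p\Pi-p'\Pi'),\qquad0<i+j\theta(\bx)\le2^{K+2}\le\LL.
\]
We claim that, for any $g$,
\begin{equation}\label{eq:unique}
\text{at most one edge from this state has a given label $p'$ and $p'\mid v_1$.}
\end{equation}
Indeed, with $\bu'=g\bx'$, the divisibility says that $iu_1\equiv-\ve p\Pi u_1'\pmod{p'}$. This allows at most one class of $i$. For two such edges, $(\Pi_1'-\Pi_2')\theta(\bx)$ would be within $O(\LL/P)$ of an integer, so $\Pi_1'=\Pi_2'$. This determines the array and then $i$.

Now fix the second array, and let $a_2=\Pi'/D$. The condition $a_2\mid v_1$ likewise allows at most one class of $i$ modulo $a_2$. The conditions modulo $c_0$ put $(i,p')$ in at most one coset of index $c_0$, since $u_2$ and $u_2'$ generate the unit ideal. Being hit by a given prime $\ell$ is a further condition of index $\ell$. The sum of $1/(a_2c_0)$ over second arrays is at most $d$. By \eqref{eq:lattice}, there are thus $O(\LL dP)$ edges from the state that are active apart from the conditions $p\mid u_1$ and $p'\mid v_1$. Of these, $O(\LL dP/\ell+P^{0.96})$ are hit by $\ell$.

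The condition $p'\mid v_1$ has probability $1/(p'+1)$, and these conditions are independent for different $p'$. An edge with label $\ell$ and $\ell\mid v_1$ is not hit by $\ell$. So \eqref{eq:unique} and Chernoff's bound let us assume that
\begin{equation}\label{eq:deg}
\begin{gathered}
\text{each state lies on $O(\LL d)$ active edges,}\\
\text{of which $O(\LL d/y_0)$ are hit by any one prime.}
\end{gathered}
\end{equation}
The argument for second states is symmetric, as $u_1v_2-\ve p\Pi=v_1u_2-\ve p'\Pi'$ on edges.

\emph{Averaging the weights.} Write $g=\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)g_0$, where $g_0$ is Haar distributed, the components $z_\ell\in\Z_\ell$ are independent and uniform for $y_0<\ell\le Z$, and $z_\ell=0$ otherwise. Condition on $g_0$. This fixes the first coordinates and the set of active pairs. A number $c_1$ coprime to $u_1v_1$ hits a pair with probability $1/c_1$. The number of hits has second moment $O(\LL^3)$, so
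\[
\E_zw=\bar w+O(\LL^{3-B_1}).
\]
By \eqref{eq:deg}, this error contributes $O(\LL^{4-B_1}d)$ to the norm.

Apply Lemma \ref{lem:matrix}(ii) to the Hermitian matrix $\left(\begin{smallmatrix}0&\mathbf A\\\mathbf A^*&0\end{smallmatrix}\right)$, where $\mathbf A$ has entries $w$ on active edges. Resampling $z_\ell$ changes only the edges hit by $\ell$ before or afterwards. By a union bound, we may assume that \eqref{eq:deg} holds for all values of $z_\ell$ modulo $\ell$. We may also assume that no edge is hit by more than $\LL$ primes. Taking row sums,
\[
\|\mathbf V\|\ll\LL^{2B_1}\cdot\LL^2d\cdot\LL d/y_0.
\]
By the choice of $B_1$ and $B_2$, we may therefore replace $w$ by $\bar w$.

\emph{Averaging the labels.} For each $c_1$, the condition $(c_1,u_1v_1)=1$ only deletes rows and columns, and $\sum1/c_1\ll\LL$. So fix $c_1$, and condition on $g$ at the primes up to $E$. Let $\BB$ have entries $\gamma(a,c)\gamma(b,c)(\one_{T=0}-\kappa(T))$ at the pairs that are active apart from the conditions $p\mid u_1$ and $p'\mid v_1$. Let $R_p$ select the rows with label $p$ and $p\mid u_1$, and let $R'_{p'}$ do the same for columns. These projections are independent, for $p\in\mathcal S$ and $p'\notin\mathcal S$. We claim that
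\[
\|R_p\BB\|^2,\ \|\BB R'_{p'}\|^2\ll\LL dP,\qquad\|R_p\BB R'_{p'}\|\ll1.
\]
For the part $\one_{T=0}$, this follows from Schur's test, \eqref{eq:unique} and the count of edges above. For the other part, $|\kappa|\le P^{-1+o(1)}$. Given one state and the other label, there are at most $P^{1+o(1)}$ linked states. By \eqref{eq:lattice}, at most $P^{0.95+o(1)}$ of them have first coordinate divisible by that label. Schur's test again suffices.

Three applications of Lemma \ref{lem:matrix}(i), with $u=\LL$, now let us assume that
\[
\Big\|\Big(\sum_pR_p\Big)\BB\Big(\sum_{p'}R'_{p'}\Big)\Big\|^2\ll\|\BB\|^2/P^2+\LL^3d.
\]
Since $d$ exceeds any fixed power of $\LL$, it remains to show that $\|\BB\|\le P$.

\emph{Minor arcs.} At a cost $E^{O(1)}$, fix both arrays, and fix the vectors and labels modulo $c_0$. Apart from bounded row and column factors, the entry at $(\bx,p),(\by,p')$ is
\[
\int_0^1\big(1-\hat\kappa(Dc_0\vartheta)\big)\,e^{2\pi i\vartheta(\det(\bx,\by)-\ve p\Pi+\ve p'\Pi')}\,d\vartheta.
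\]
Here $\hat\kappa(\vartheta)=\sum_\xi\hat\psi(H(\vartheta-\xi))\ll1$, with $\xi$ running over the rationals of denominator at most $Q$. By Parseval's identity in $p$ and in $p'$, the norm is at most
\[
\sup_\vartheta|1-\hat\kappa(Dc_0\vartheta)|\cdot\big\|\big(e^{2\pi i\vartheta\det(\bx,\by)}\big)_{\bx,\by}\big\|.
\]
The vectors of the chart satisfy $|j|\le E^5P$ and $|i+j\theta_0|\le4E$. By our bound for collinear points and Minkowski's second theorem, in a suitable basis of $\Z^2$ they lie in a box with sides $N_1,N_2\ll P^{0.95}$ and $N_1N_2\le E^{O(1)}P$.

Choose a reduced fraction with denominator $q\le PQ^{-1/3}$ within $Q^{1/3}/(qP)$ of $\vartheta$. If $q\le Q$, then $1-\hat\kappa(Dc_0\vartheta)\ll Q^{-1/2}$, and the matrix has norm at most $N_1N_2$. Suppose that $q>Q$. On the box, the matrix is a tensor product of two matrices $(e^{\pm2\pi i\vartheta mn})$. By Vinogradov's bilinear estimate its norm is
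\[
\ll(N_1/q+1)(N_2+q\log q)\le E^{O(1)}PQ^{-1/3}.
\]
In both cases we conclude that $\|\BB\|\le E^{O(1)}PQ^{-1/3}\le P$.
\end{proof}

\subsection{Integer frames}
Let $\mathcal F$ be the set of $\left(\begin{smallmatrix}u&u'\\s&s'\end{smallmatrix}\right)\in SL_2(\Z)$ with $0\le u'<u\le4EPM_0$ and $0<s\le2N_0$. It has $XP^{1+o(1)}$ elements. For $q=X^{o(1)}$ and an interval $I\subset[0,1)$, the proportion of $\mathcal F$ lying in a given class modulo $q$ and having $u'/u\in I$ is
\begin{equation}\label{eq:equi}
|I|/|SL_2(\Z/q\Z)|+O(X^{-\eta}).
\end{equation}
To see this, note that the primitive first columns are equidistributed modulo $q$. Given a first column, the completions in the given class determine $u'$ modulo $uq$. So we need equidistribution of $u'/(uq)$ modulo $1$. Suppose that $u$ has the shorter range. Fix $u=u_0u_1$, with $u_0$ composed of primes dividing $q$ and $(u_1,q)=1$. We may assume that $u_0$ is at most a small power of $X$. Fixing $s$ modulo $u_0q$ determines $u'$ modulo $u_0q$, while $su'\equiv-1\pmod{u_1}$. The Weyl sums over $s$ are then incomplete Kloosterman sums, and Weil's bound and the Erd\H{o}s--Tur\'an inequality give \eqref{eq:equi}. If $s$ has the shorter range, use $u'/u=s'/s-1/(us)$ and exchange roles.

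We claim that Lemma \ref{lem:random} also holds for $g$ uniform in $\mathcal F$. The trace is a sum of $P^{O(k)}$ terms $\Phi$, each bounded by $P^{O(k)}$. Each is determined by which prime powers up to $Z$ divide $O(k)$ quantities of the form $u_1$ or $u_1v_2-\ve p\Pi$. Let $\mathcal Q$ be the set of primes up to $Z$ dividing one of these quantities. Under Haar measure, primes $\ell$ belong to $\mathcal Q$ independently, with probability $O(k/\ell)$.

By M\"obius inversion, $\Phi=\sum_{\mathcal U\subset\mathcal Q}\Phi_{\mathcal U}$, where $|\Phi_{\mathcal U}|\le2^{|\mathcal U|}P^{O(k)}$ and $\Phi_{\mathcal U}$ is periodic in $g$ with modulus at most $Z^{|\mathcal U|}$. Truncate at $|\mathcal U|\le n:=\lfloor\LL^{0.2}\rfloor$. The error is at most $P^{O(k)}5^n\binom{|\mathcal Q|}n$. Since $Z^n=X^{o(1)}$, \eqref{eq:equi} shows that both the truncated sum and this majorant have the same mean under the two measures, up to $O(X^{-\eta})$. The Haar mean of the majorant is at most
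\[
P^{O(k)}\,O(k\log\LL)^n/n!\le e^{-n}.
\]
This proves the claim. By Markov's inequality, all but a proportion $P^{O(1)}4^{-k}$ of $g\in\mathcal F$ satisfy
\begin{equation}\label{eq:norm}
\|\mathbf M(g)\|\le2d\LL^{-B}\quad\text{for every chart.}
\end{equation}

The vector of an actual state is the first column of a unique element of $\mathcal F$. Call the state Diophantine if the corresponding $u'/u$ is. The other values of $u'/u$ lie in a union of at most $P$ intervals, of total length $O(P^{-0.4})$. We show that pairs containing a non-Diophantine state are negligible. Fix $u'/u$ to within $P^{-2}$, and fix the two labels and arrays, for which there are $P^{2+o(1)}$ choices. The possible coordinates of the other vector in this frame then have total weight at most $P^{o(1)}$ under $\one_{T=0}+|\kappa(T)|$. By \eqref{eq:equi}, a proportion $O(P^{-2})$ of these frames have $p\mid u_1$ and $p'\mid v_1$. So these pairs contribute at most $XP^{0.6+o(1)}$ to either bilinear form.

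Divide the Diophantine actual states into groups according to the slope $u_2/u_1$, using intervals of length $E^2P/(PM_0)^2$. Linked states lie in the same or adjacent groups. Choose one state from each nonempty group, and let $g$ be its frame. Then $g^{-1}$ carries this group and its two neighbours into the chart of $\lambda(\bx)=(g\bx)_1/M_0$. The groups whose frames fail \eqref{eq:norm} contribute at most $XP^{O(1)}4^{-k}$, which is negligible. There are $O(XP\prod|\mathcal P_i|^M)$ actual states, so the other groups contribute
\[
\ll\LL^{2-B}dXP\prod|\mathcal P_i|^M\ll\mathcal N\LL^{3-B}XAV^2/c_0
\]
to the bilinear form of $\mathbf M$. This is acceptable in \eqref{eq:goal}.

\subsection{Major arcs}\label{sec:major}
It remains to bound the bilinear form of $\bar w\kappa(T)$ over all actual states. Fix $c_1$, which carries the weight $1/c_1$, and fix the two arrays. The corresponding part of the form is
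\begin{equation}\label{eq:major}
\frac1H\sum_{p,p'}\gamma_p\gamma'_{p'}\sum_{u,u'}F(u)F(u')\mathcal K(u,u')\psi(T/H),
\end{equation}
where $|\gamma_p|,|\gamma'_{p'}|\le1$, $c_0T=b(u-\ve)-a(u'-\ve)$, and
\[
\mathcal K(u,u')=\one_{u\equiv u'\equiv\ve\ (\mathrm{mod}\ c_0)}\sum_{q\le Q}\mathfrak c_q(T).
\]
Since $u$ and $u'$ are $Z$-rough, we may expand the $q$th term in characters $\chi(u)\chi'(u')$ modulo $qc_0$.

Consider a term in which $\chi$ and $\chi'$ are not both induced by $\chi_1$. We follow Matom\"aki and Radziwi\l\l\ \cite{MR}. Fix $p$ and $p'$ modulo $qc_0$. Regard $\psi(T/H)$ as a function of $\log p$, $\log p'$, $\log u$ and $X\log(bu/au')$, cut off smoothly in the first three variables. The diameter of its support and its derivatives of bounded order are $Q^{O(1)}$. Fourier inversion and Cauchy--Schwarz bound the term by $Q^{O(1)}XP(I_\chi I_{\chi'})^{1/2}$, where
\[
I_\chi=\sup_{|\gamma_p|\le1}\int\Big|G(t)\sum_u\frac{F(u)\chi(u)}{u^{1+it}}\Big|^2\frac{dt}{1+(t/X)^2},\qquad G(t)=\sum_{P<p\le2P}\frac{\gamma_p}{p^{1+it}}.
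\]
The mean value theorem gives $I_\chi\le E^{O(1)}$. For a small fixed $\delta>0$, it also shows that the $t$ with $|t|>X^2$ or $|G(t)|\le P^{-\delta}$ contribute $O(P^{-\delta})$.

Apply the discrete mean value theorem to $G^j$, with $j=\lceil2\log X/\log P\rceil$. It shows that a $1$-spaced set of the remaining $t$ has at most $X^{4\delta+o(1)}$ elements. For $|t|\le2X^2$, van der Corput's estimates give $\sum_{N_0<n\le2N_0}n^{it}\ll N_0/(1+|t|)+N_0^{1-\eta}$. So if $\delta$ is small, the Hal\'asz--Montgomery inequality bounds the sum of $|\sum\alpha'_n\chi(n)n^{-1-it}|^2$ over such a set by $\LL^{O(1)}$. Together with \eqref{eq:mu}, this gives $I_\chi\ll P^{-\delta}$ whenever $\chi$ is not induced by $\chi_1$. All these terms, summed over $c_1$ and the arrays, therefore contribute $O(XP^{1-\eta})$.

There remains $\widehat{\mathcal K}\chi_1(uu')$, where $\widehat{\mathcal K}$ is the mean of $\mathcal K(u,u')\chi_1(uu')$ over $u,u'\in\widehat\Z^\times$. The contribution of each $q$ factors over primes. For each $\ell$ we sum the absolute values of the local factors over the exponent $j$ of $\ell$ in $q$. Recall that $(a,b)=1$.
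\begin{itemize}
\item If $\ell\mid c_0$ is odd, then $T$ is uniform in $\Z_\ell$ and only $j=0$ contributes. The sum is $\phi(\ell^e)^{-2}$, where $\ell^e\parallel c_0$. For $\ell=2$ only $j\le3$ contribute, and the same bound holds up to a constant.
\item If $\ell\nmid2c_0q_1$, then only $j\le1$ contribute, and the sum is $1+O(1/\ell)$.
\item If $\ell\mid q_1$ and $\ell\nmid2c_0$, then only $j=1$ contributes. It gives
\[
\frac{\ell}{(\ell-1)^2}\Big|\sum_{h\bmod\ell}\Big(\frac{(ah+\ve)(bh+\ve)}{\ell}\Big)\Big|\le\frac{\ell\cdot(\ell,a-b)}{(\ell-1)^2}.
\]
\end{itemize}
Hence $\widehat{\mathcal K}\ll\LL^{O(1)}c_0^{-2}(q_1,c_0)(q_1,a-b)/q_1$.

For given $a,b$, there are $O(c_0H)$ possible values of $bu-au'$. For each, $\sum|F(u)F(u')|\ll\LL^{O(1)}X/A$ by divisor bounds in progressions. A divisor $e$ of $a-b$ is coprime to $ab$, so $e\mid a-b$ puts $p$ in one class modulo $e$. The mean of $(q_1,a-b)$ over integers $p\in(P,2P]$ with $(a,b)=1$ therefore contributes a factor $O(\tau(q_1))$. Thus this part of \eqref{eq:major} is
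\[
\ll\LL^{O(1)}\frac{XP^2}{Ac_0}\cdot\frac{\tau(q_1)(q_1,c_0)}{q_1}.
\]
There are at most $\mathcal N\prod|\mathcal P_i|^2$ pairs of arrays, and $P\prod|\mathcal P_i|\le\LL AV$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:T}.\qed

\section{A common random model}\label{sec:model}

For $w\ge1$, let $\MM_w$ be the multiplicative monoid of elements of $\widehat\Z=\prod\Z_\ell$ with no zero component, taken modulo units at the primes above $w$. An element thus records its exponent at every prime, and its full component at each $\ell\le w$. We write $\PP$ and $\E$ for Haar measure and its expectation; densities are taken with respect to $\PP$.

Let $\xi_y$ be the random element whose components are $U_\ell-\ve$ for $\ell\le y$, with $U_\ell$ a uniform unit, and $1$ for $\ell>y$. Let $\Xi$ agree with $\xi_w$ at the primes up to $w$ and be Haar distributed at the others. For a positive integer $n$, the law of $n\Xi$ has density
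\begin{equation}\label{eq:dens}
n\,\one_{n\mid v}\,\nu_w(v/n+\ve).
\end{equation}
For an integer $t$, let $\mathsf p_t$ be a random prime in $(X_{t-1},X_t]$, with probabilities proportional to $1/f(p)$. Our model $\zeta_{t,y}$ for $f(\mathsf p_t)$ agrees with $\xi_y$ at the primes up to $y$. At the other primes it has the exponents of a random $y$-rough integer $r\in(X_{t-1},X_t]$, with probabilities proportional to $\Gamma_y/(r\log r)$. For $w\le y\le X_{0.9t}$, both normalizing constants are $1+O(e^{-\eta t})$. Put $y_t=X_{t/10^4}$ and $\zeta_t=\zeta_{t,y_t}$. Random factors in a product are always independent.

The exponent of $\ell$ in $U_\ell-\ve$ equals $j\ge1$ with probability $\ell^{-j}$, for either sign $\ve$. We note three consequences.
\begin{enumerate}
\item[(a)] This exponent is distributed as a Haar exponent plus an independent Bernoulli variable of mean $(\ell-1)^{-2}$.
\item[(b)] The law of $\zeta_t$ is at most a constant times that of $\xi_{X_t}$.
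\item[(c)] For $y_t\le y\le X_{0.9t}$, the laws of $\zeta_t$ and $\zeta_{t,y}$ are within $O(e^{-\eta t})$.
\end{enumerate}
For (c), note that the $y$-smooth part of $r$ is below $X_{0.95t}$ with probability $1-O(e^{-t})$, and that the two laws for the exponent of $\ell$ differ by $O(1/\ell^2)$.

\subsection{Replacing a shifted prime}
\begin{lem}\label{lem:swap}
Let $1\le w\le t^3$. Write $s(\cdot)$ for the $y_t$-smooth part. The laws of $\big(s(f(\mathsf p_t)),\,\Xi f(\mathsf p_t)\big)$ and $\big(s(\zeta_t),\,\Xi\zeta_t\big)$ are within $O(e^{-\eta t})$.
\end{lem}

\begin{proof}
Put $\LL=e^t$, $y=y_t$ and $\LL_1=\LL/\log y$, and define marks with $\beta=1/300$. Their prime factors lie in $(y,X_{t/100}]$. Write $f(\mathsf p_t)=sr$ with $r$ being $y$-rough. At a cost $O(e^{-\eta t})$ in each law, we may use the range $X_{t-1}<sr\le X_t$ and impose the following conditions:
\begin{itemize}
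\item $r$ is squarefree and $P^+(r)>X_t^{1/t^2}$;
\item $r$ has at least $0.8t$ prime factors above $X_{t/100}$;
\item the $X_{t/100}$-smooth part of $sr$ is at most $\exp(\LL^{0.7})$.
\end{itemize}
For the first law, the second condition uses the sieve applied to $P^+(r)$.

The exponents at the primes in $(w,y]$ are determined by $s$ and by independent data. So it suffices to compare the laws of $(s,z,u)$, where $z$ is the component of the product at the primes up to $w$, divided by $s$, and $u$ is its part in $(y,X_t]$. Their distance is
\[
\ll e^{-\eta t}+\sum_s\frac1s\,\E\Big|\sum_{r\mid u}F(r)\Big|,
\]
where $z$ and $u$ are now Haar distributed, and
\[
F(r)=\frac{\Lambda'(sr+\ve)\nu_w(z/r+\ve)-\E_U\,\nu_y(sU+\ve)\nu_w(z/U+\ve)}{\log(sr)},
\]
with $U$ a uniform unit.

Apply Cauchy--Schwarz with the weight $2^{\omega(u)}$, whose mean is $\asymp\LL_1$. For squarefree $n$, the mean of $2^{-\omega(u)}\one_{n\mid u}$ is $\psi(n)\E2^{-\omega(u)}$, where $\psi(n)=\prod_{\ell\mid n}(2\ell-1)^{-1}$ and $\E2^{-\omega(u)}\asymp\LL_1^{-1/2}$. So we must show that
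\begin{equation}\label{eq:second}
\LL_1^{1/2}\log y\sum_s\frac1s\sum_{r,r'}\psi([r,r'])\,\E_zF(r)F(r')\ll e^{-\eta t}.
\end{equation}

Sieving over the largest prime factors, the larger one first, gains $t^{O(1)}/\LL$ for each distinct primality condition. The terms with $r=r'$ thus contribute $\ll t^{O(1)}(\LL\log y)^{1/2}2^{-0.8t}\ll e^{-\eta t}$. For $r\ne r'$, note that $\sum\psi([r,r'])\ll\LL_1^{3/2}$. By Remark (ii) after Theorem \ref{thm:T}, this bound gains a factor $e^{-\eta t}$ if no mark divides $r/(r,r')$. So those terms are also acceptable.

In the other terms, write $sr=cah$, where $a$ is the least mark dividing $r/(r,r')$ and $h$ is the $X_{t/100}$-rough part. Fix $r'/(r,r')$, whose weights $\psi$ sum to $O(\LL)$. The number $(r,r')$ is the product of a divisor of $c$ and a divisor of $h$. The function $\E_z\nu_w(z/r+\ve)\nu_w(z/U+\ve)$ of the unit $r/U$ is positive definite. Hence it is a combination of Dirichlet characters with coefficients of total size $\Gamma_w$. After this expansion and partial summation in $sr$, Theorem \ref{thm:T} and Remark (i) apply. They let us replace $\Lambda'$ by $\nu_y$ in $F(r)$.

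Finally, sum over the largest prime $p$ of $a$, with everything else fixed. It runs over an interval, with a monotone weight and $O(\LL)$ primes omitted. The product $\nu_y(sr+\ve)\nu_w(z/r+\ve)$ excludes at most two classes of $p$ modulo each prime up to $y$. By the fundamental lemma and the Bombieri--Vinogradov theorem, we may replace it by its mean over units. The error is smaller than any power of $1/\LL$, and the two terms of $F(r)$ now cancel. This proves \eqref{eq:second}.
\end{proof}

\subsection{Comparing $\phi$ with $\sigma$}
From now on $w=N$, $\MM=\MM_w$ and $y=X_{N/3}$. For $d\in\GG_2$, the scales $t_j$ are those of its good tuple.

\begin{lem}\label{lem:A}
There is a probability density $A$ on $\MM$, depending only on the exponents of the primes up to $y$, with the following property for both $f=\phi$ and $f=\sigma$. Choose $d\in\GG_2$ with probability proportional to $1/d$, and let $v=d\,\Xi\,\xi_y$. Then the law of $v$ is within $\delta_H$ of the law with density $A$. Moreover, with probability $1-\delta_H$,
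\[
\Big|\log A(v)-\frac{a_1N}3-\sum_{j=2}^La_jt_j\Big|\le N^{0.85}.
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:sets}, we may choose the tuple from $\Delta_2$ instead. Fix its tail $e$. With probability $1-\delta_H$, the whole unit cube with integer vertices containing $(t_j)$ lies in $\Delta_2(e)$. Given that cube, we may take the $p_j$ to be independent copies of $\mathsf p_{\lceil t_j\rceil}$. The errors here and in the applications of Lemma \ref{lem:swap} below total $O(\sum_{j\le J}e^{-\eta t_j})=\delta_H$.

\emph{Unit parts.} For $j\le L/2$ we have $w\le t_j^3$. So we may replace these $f(p_j)$, one at a time, by $\zeta_{\lceil t_j\rceil}$. At each $\ell\le w$, the product then contains $n\ge L/3$ independent factors $U_\ell-\ve$. Condition on their exponents. If one is positive, the unit part of the product is uniform. This always happens for $\ell=2$, and with probability $1-2^{-n}$ for $\ell=3$. Otherwise, and for $\ell\ge5$, the unit part has only $\ell-2$ nonzero nontrivial Fourier coefficients, each of modulus $(\ell-2)^{-n}$. Hence the law of $v$ is within $o(1)$ of a law invariant under units. It remains to consider exponents.

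\emph{Exponents.} By (a), the exponents of $\Xi$ contain an independent Haar summand. So Lemma \ref{lem:swap} with $w=1$ lets us replace every $f(p_j)$, $j\le J$, by $\zeta_{\lceil t_j\rceil}$. If $J''=J-O(1)$, then $e$ and the factors with $j>J''$ involve a bounded set of primes, with exponents bounded in probability. At each of those primes, the other factors contribute a sum of at least $L/3$ independent, identically distributed, aperiodic exponents. Deleting $e$ and these factors therefore changes the law by $o(1)$. We are left with the exponents of
\begin{equation}\label{eq:model}
\Xi\,\xi_y\prod_{2\le j\le J''}\zeta_{\lceil t_j\rceil},
\end{equation}
whose law, given the $t_j$, does not depend on $f$.

\emph{Tails.} We show that the law of $(t_j)_{j\le J''}$ hardly depends on $e$, if $J-J''$ is large in terms of $H$. Let $e$ and $e'$ be tails for either function, and put $J'=J-H'$. As $x\to\infty$, the variable $(L/N)\sum_{J'<j\le J}g_js_j$ tends in total variation to a gamma variable of shape $H'$. Since $\Theta_{J+1}\ll HN/L$, we can couple the two simplices so that the values of $\Theta_{J'+1}$ agree, with probability $1-O_H(H'^{-1/2})-o(1)$. We then choose the same $s_j$ for all $j\le J'$. For these $j$, \eqref{eq:g} gives
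\[
t_j-t_j'=\sum_{i>J'}(g_{i-j}-\rho^jg_i)(s_i-s_i')\ll\sum_{i>J'}|s_i-s_i'|,
\]
which is $O_{H,H'}(1)$ with probability $1-\delta_H$.

So, given the coordinates beyond $J'$, the two laws differ by a bounded translation. Translating only the coordinates $j\le J''$ changes the $g_js_j$ by a total of $O_{H,H'}(\rho^{L-J''}N/L)$. This moves the uniform law by $O_{H,H'}(\rho^{L-J''})$. Choose $H'$, and then $J-J''$, so large that the total error is $\delta_H$.

Now fix one tail. Let $A$ be the density of the unit-invariant law whose exponents are those of \eqref{eq:model}, with $(t_j)$ drawn from the typical part of its simplex. This proves the first claim.

\emph{The size of $A$.} It suffices to work under this law, with $t_j=0$ for $j>J''$. Put $t_0=t_1=N/3$ and $\Theta=\sum_{j\ge1}a_jt_j$. By Kolmogorov's inequality, with probability $1-o(1)$ the $y$-smooth part of $v$ is at most $x$ and
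\begin{equation}\label{eq:profile}
\Omega(v;u),\ \omega(v;u)=\sum_{j\ge0}\min(u,t_j)+O(N^{0.6})\qquad(0\le u\le N/3).
\end{equation}
The exponents of $\xi_X$ are those of a given integer $n$ with probability at most $1/(\phi(n)\Gamma_X)$. So by (b) and Lemma \ref{lem:max}, these conditions imply $A(v)\le\exp(\Theta+N^{0.7})$.

In the other direction, $\prod_{1\le i\le L}(1+1/i)^{\omega(v;t_i)}e^{-t_i}$ has Haar mean at most $e^{O(L^2)}$. By the case of equality in Lemma \ref{lem:max}, the set \eqref{eq:profile} thus has Haar measure at most $\exp(-\Theta+N^{0.7})$. Its subset where $A\le\exp(\Theta-N^{0.8})$ has probability at most $\exp(N^{0.7}-N^{0.8})$ under our law. Summing over the $N^{O(L)}$ choices of the $\lceil t_j\rceil$ completes the proof.
\end{proof}

\section{Counting common values}\label{sec:count}

A \emph{family} $\EE$ for $f$ is a finite set of pairs $(p_1,d)$ with $N/10\le\log_2p_1\le N-4\log N$ and $P^+(d)\le p_1$. Each pair has a \emph{product} $v_1=f(p_1)d$. The family \emph{represents} the integers $f(p_0)v_1$ with $p_0>x^{1/3}$. Its \emph{intensity} is the function on $\MM$ given by
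\[
\lambda_\EE(v)=\frac1{\log x}\sum_{(p_1,d)\in\EE,\ v_1\mid v}\nu_w(v/v_1+\ve).
\]
We first prove an upper bound valid for all families, then the Poisson law, and finally we evaluate the resulting integral.

\subsection{An upper bound}\label{sec:upper}
\begin{lem}\label{lem:weak}
If the numbers $d$ occurring in $\EE$ have mass at most $S$, then $\E\min(1,\theta\lambda_\EE)^2\ll\theta S/\log x$ for all $\theta>0$.
\end{lem}

\begin{proof}
Let $M_t$ be the sum over $d$ of $1/d$ times the density of $d\,\Xi\,\xi_{X_t}$, where only the components at primes up to $X_t$ are observed. This is a martingale with mean at most $S$. With probability at least $1/3$, no prime in $(X_t,X_{t+1}]$ divides $v$, and then
\[
M_{t+1}\le M_t\prod_{X_t<\ell\le X_{t+1}}\Big(1-\frac1{\ell-1}\Big)\le M_t/2.
\]
Group the pairs by $t=\lceil\log_2p_1\rceil$. Since $P^+(d)\le X_t$, it follows from \eqref{eq:dens}, Lemma \ref{lem:swap} and (b) that $\lambda_\EE\log x\ll\sum_tM_t$, up to an error of mean $O(e^{-\eta N}S)$. Now apply Lemma \ref{lem:mart}.
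\end{proof}

Let $W=\prod_{\ell\le w}\ell\le\log^2x$, and let $z$ be $x^{1/N^2}$ or $X_{0.61N}$. Write $v=mn$, with $m$ the $z$-smooth part. A \emph{cell} is specified by $m$ and by $n\bmod W$; we regard it both as a set of integers up to $x$ and as a subset of $\MM$. Call it \emph{good} if $m\le z^{N^{3/2}}$ and
\begin{equation}\label{eq:sing}
\sum_{\ell\mid E,\ \ell>w}\frac1\ell\le(\log N)^{-1/2}
\end{equation}
for $E=m$ and for every nonzero $E=b\pm b'$ with $b,b'$ coprime divisors of $m$.

The function $\exp(N\log N\sum_{\ell\mid E,\,\ell>w}1/\ell)$ has mean at most $e^N$ on every initial interval of integers $E$. So \eqref{eq:sing} fails for a proportion at most $\exp(N-N\sqrt{\log N})$ of them. Summing $1/(bb')$ over the offending pairs, we see that the bad cells contain $O(x/\log^2x)$ integers and have measure $O(1/\log^2x)$.

A good cell $\mathcal C$ contains $(1+o(1))x\PP(\mathcal C)$ integers. Take a fixed number of distinct forms $F_i(n)=b_in\pm1$ with $b_i\mid m$. Each $\nu_w(F_i)$ is constant on $\mathcal C$. By \eqref{eq:sing}, the primes above $w$ contribute $1+o(1)$ to the singular series. So the sieve gives
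\begin{align}
\#\{v\in\mathcal C:\text{all $F_i(n)$ are primes}>x^{1/3}\}&\ll x\PP(\mathcal C)\prod_i\frac{\nu_w(F_i)}{\log x},\label{eq:cell1}\\
\sum_{v\in\mathcal C}\prod_i\nu_z(F_i(n))&=(1+o(1))x\PP(\mathcal C)\prod_i\nu_w(F_i).\label{eq:cell2}
\end{align}

\begin{lem}\label{lem:upper}
Let $\EE$ and $\EE'$ be families for $\phi$ and $\sigma$ whose numbers $d$ have masses at most $S$ and $S'$. The number of integers up to $x$ represented by both is $\ll(\sqrt{SS'}+1)x/\log x$.
\end{lem}

\begin{proof}
Take $z=x^{1/N^2}$, so that all products $v_1$ are $z$-smooth. Apply \eqref{eq:cell1} to the pairs of forms $(m/v_1)n+1$ and $(m/v_1')n-1$. The good cells contribute $\ll x\E\min(1,\lambda_\EE\lambda_{\EE'})$. This minimum is at most $\min(1,\theta\lambda_\EE)^2+\min(1,\lambda_{\EE'}/\theta)^2$. Apply Lemma \ref{lem:weak} with $\theta=\sqrt{S'/S}$.
\end{proof}

With Lemma \ref{lem:reduce} and Proposition \ref{prop:sets}, this already gives $V_{\phi,\sigma}(x)\ll V_\phi(x)\log_3x/\log_2x$.

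\subsection{The Poisson law}
Put $T_-=\lceil N/2\rceil$ and $T_+=\lfloor0.6N\rfloor$. Let $\EE_f$ be the family of all pairs with $d\in\GG_2$ and $T_-<\log_2p_1\le T_+$, and let $\lambda_f$ be its intensity. Put $\Phi(\alpha,\alpha')=(1-e^{-\alpha})(1-e^{-\alpha'})$.

\begin{prop}\label{prop:poisson}
For each $f$, let $\EE'_f\subset\EE_f$ be a family whose products are distinct, with intensity $\lambda'_f$. The number of integers up to $x$ represented by both $\EE'_\phi$ and $\EE'_\sigma$ is
\[
x\,\E\,\Phi(\lambda'_\phi,\lambda'_\sigma)+o(xY_2/\log x).
\]
\end{prop}

\begin{proof}
Take $z=X_{0.61N}$ and fix a large $R$. Let $\mathcal R$ be the union of the good cells on which $\lambda_\phi+\lambda_\sigma\le R$. By Lemma \ref{lem:weak}, the other cells contribute $O(xY_2/(R\log x))$ to both sides, and
\begin{equation}\label{eq:pair}
\E\,\one_{\mathcal R}\lambda_\phi\lambda_\sigma\ll RY_2/\log x.
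\end{equation}
Let $Z_f(v)$ count the representations of $v$ by $\EE_f'$. We claim that for fixed $i,j\ge1$,
\begin{equation}\label{eq:moments}
\sum_{v\in\mathcal R}\binom{Z_\phi(v)}i\binom{Z_\sigma(v)}j=x\,\E\,\one_{\mathcal R}\frac{(\lambda'_\phi)^i(\lambda'_\sigma)^j}{i!\,j!}+o\Big(\frac{xY_2}{\log x}\Big).
\end{equation}
Granting this, expand $\one_{Z_\phi\ge1}$ and $\one_{Z_\sigma\ge1}$ by Bonferroni's inequalities to order $n$. By \eqref{eq:pair} and \eqref{eq:moments}, the truncation error is $O_R(R^n/n!)\,xY_2/\log x$. The proposition follows on letting $n$, and then $R$, tend to infinity.

Both sides of \eqref{eq:moments} are sums over tuples of $k=i+j$ products $v^{(1)},\dots,v^{(k)}$ dividing $m$. Define marks with $\LL=\log x$ and $\beta=10^{-5}$. Call a tuple \emph{separated} if, for each $l$, some mark is coprime to $v^{(l)}$ and divides all the other products. The products in such a tuple are distinct.

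For separated tuples, we replace the indicator that $(m/v^{(l)})n\pm1$ is prime by $\Lambda'/\log x$. This costs a factor $1+o(1)$, the range $v\le x\exp(-\sqrt{\log x})$ being negligible. We then replace $\Lambda'$ by $\nu_z$, for one $l$ at a time. To do so, fix $v^{(l)}$ and $n\bmod W$, and write $m/v^{(l)}=ca$, where $a$ is the least mark as above. The other coefficients $m/v^{(l')}$ divide $cv^{(l)}$. Once they and $c$ are fixed, the other forms do not depend on $a$, and all conditions on the tuple and the cell are conditions on $a$ alone. So Theorem \ref{thm:T} and Remark (i) apply, with $h=n$ and $X=x/v^{(l)}$. The total error is $O(x\LL^{-B})$ for any $B$. Now \eqref{eq:cell2} and \eqref{eq:pair} give the separated part of \eqref{eq:moments}.

By \eqref{eq:cell1}, it remains to show that the nonseparated tuples contribute $O_R(e^{-\eta N}Y_2/\log x)$ to $\E\one_{\mathcal R}(\lambda_\phi+\lambda_\sigma)^k$. Split $\lambda_f$ into pieces according to $d$, $t=\lceil\log_2p_1\rceil$, and the $y_t$-smooth part $s$ of $f(p_1)$. The primes in marks lie below $y_t$, so separation depends only on these data. Replace each piece by its model from Lemma \ref{lem:swap}. The sum $\mathfrak d$ of the absolute differences has mean $O(e^{-\eta N}Y_2/\log x)$. Where $\mathfrak d>1$, we bound the contribution by $R^k\mathfrak d$. Elsewhere on $\mathcal R$, the model intensities total at most $R+1$, and the replacement costs $O_R(\mathfrak d)$.

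In the model, fix $v$ and all the $d^{(l)}$ and $t^{(l)}$. A prime in $(w,y_t]$ that exactly divides $v$ and does not divide $d$ divides $s$ with probability between $1/3$ and $2/3$. These events are independent over the primes and over the members of the tuple. So each prime in the ranges for marks that exactly divides $v$, and does not divide $d^{(l)}$, has probability at least $3^{-k}$ of dividing every product except $v^{(l)}$. Sum over the other members, at a cost $(R+1)^{k-1}$, and integrate $v$ against the law of $d^{(l)}\Xi\zeta_{t^{(l)}}$. By Remark (ii) after Theorem \ref{thm:T}, separation fails at $l$ with probability $O(e^{-\eta N})$. Summing over $d^{(l)}$ and $t^{(l)}$ gives the required bound.
\end{proof}

\subsection{Denouement}
Let $S_f=S(\GG_2)$. For $d\in\GG_2$, let $A_d$ be $1/d$ times the density of $d\,\Xi\,\xi_y$, and let $A_f=\sum_dA_d$. With $A$ as in Lemma \ref{lem:A}, put
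\[
T_d=\frac1{a_1}\Big(N-\sum_{j=2}^La_jt_j\Big),\qquad T(v)=\frac N3+\frac{N-\log A(v)}{a_1}.
\]
Since the tuple of $d$ is typical, $T_d=(\rho+o(1))N$. Let $A'_f(v)$ be the sum of $A_d(v)$ over those $d$ with $|T_d-T(v)|\le N^{0.9}$. Lemma \ref{lem:A} says that
\[
\E|A_f-S_fA|+\E(A_f-A'_f)\le\delta_HY_2.
\]
By Markov's inequality, there is therefore a set $\mathcal O$, defined by the components at primes up to $y$, with the following properties for both $f$. On $\mathcal O$, both $A_f$ and $A'_f$ are $(1+\delta_H)S_fA$, and $T(v)=(\rho+o(1))N$. The integral of $A_f+S_fA$ over the complement of $\mathcal O$ is at most $\delta_HY_2$.

The sums $B(T',T'')$ of Lemma \ref{lem:B} are independent of the components at primes up to $y$. Fix those components, and suppose that $\alpha_f=(1+\delta_H)S_fA/\log x$. On $\mathcal O$ we then have $\log(1/\alpha_f)=a_1(T(v)-N/3)+O(\log^2N)$. Let $B=B(T',T_+)$, with $T_-\le T'\le T(v)-N^{0.92}$. Lemma \ref{lem:B}, integration by parts and dominated convergence give
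\begin{equation}\label{eq:integral}
\E_B\,\Phi(\alpha_\phi B,\alpha_\sigma B)=(1+o(1))\frac{\mathcal H(\alpha_\phi,\alpha_\sigma)}{a_1}=(1+\delta_H)\frac{A\,\mathcal H(S_\phi,S_\sigma)}{a_1\log x}.
\end{equation}
For arbitrary $\alpha_\phi,\alpha_\sigma\ge0$, the same lemma bounds the left side by $O(\alpha_\phi+\alpha_\sigma+1/y)$.

\emph{The upper bound.} Write a common value in the form given by Lemma \ref{lem:reduce}, for each function. By Lemma \ref{lem:upper} and Proposition \ref{prop:sets}, we may assume that $d\in\GG_2$ in both cases, at a cost $\delta_HxY_2/\log x$. The inequalities $s_0,s_1\ge-2N^{0.9}$ then force $t_1=(\rho+o(1))N$. So the value is represented by both $\EE_\phi$ and $\EE_\sigma$.

Apply Proposition \ref{prop:poisson}, keeping one pair for each product, and note that $\Phi$ is increasing and Lipschitz in each variable. By \eqref{eq:dens}, Lemma \ref{lem:swap} and (c),
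\[
\lambda_f\log x=A_f\,B(T_-,T_+),
\]
up to an error whose absolute value has mean $o(Y_2)$. Integrating \eqref{eq:integral} over $\mathcal O$, and using the crude bound off $\mathcal O$, we obtain
\begin{equation}\label{eq:final}
V_{\phi,\sigma}(x)\le(1+\delta_H)\frac{x\,\mathcal H(S_\phi,S_\sigma)}{a_1\log x}.
\end{equation}

\emph{The lower bound.} Consider the pairs in $\EE_f$ with $t_1>\lceil T_d-N^{0.93}\rceil$. For these,
\[
s_1=t_1-T_d+(N-\Theta_2)/a_1\ge N^{0.94},
\]
so $p_1p_2\cdots$ is slack. Let $\EE'_f$ consist of those for which it is not exceptional. By Lemma \ref{lem:slack}, the products in $\EE'_f$ are distinct, and the deleted pairs have $\sum1/v_1=O(1)$. Every integer represented by $\EE'_f$ is an $f$-value, since $p_0>p_1>p_2$. As before, up to an error whose absolute value has mean $o(Y_2)$,
\[
\lambda'_f\log x=\sum_dA_d\,B(\lceil T_d-N^{0.93}\rceil,T_+)\ge A'_f\,B(T(v)-N^{0.92},T_+).
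\]
Proposition \ref{prop:poisson} and \eqref{eq:integral} now give the inequality opposite to \eqref{eq:final}.

Finally, $\mathcal H$ is continuous and homogeneous of degree one, and $S_\phi\asymp S_\sigma$. Inserting the value of $S_f$ from Proposition \ref{prop:sets}, we find that
\[
V_{\phi,\sigma}(x)=(1+\delta_H)\frac LN\,\mathcal H\big(V_\phi(x),V_\sigma(x)\big).
\]
Since $L/N\sim2C\log_3x/\log_2x$ and $H$ is arbitrary, Theorem \ref{thm:main} follows.\qed

\end{document}
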